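\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{A Gap in Schlichting's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20F69; Secondary 22D05, 20B07, 05C25}

\keywords{Schlichting's Theorem, commensurability, growth, vertex-transitive graphs, approximate subgroups.}

\begin{abstract}
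We show that the uniform bound in Schlichting's theorem can be replaced by a stretched exponential bound at a single scale. If a commensurated subgroup $H$ of a finitely generated group is not commensurable with a normal subgroup, then the largest index $[H:H\cap gHg^{-1}]$ over words $g$ of length at most $n$ grows at least like $\exp(cn^{1/26})$. It follows that vertex-transitive graphs of growth $\exp(o(n^{1/26}))$ are quasi-isometric to Cayley graphs, and that locally compact groups of such growth are compact-by-Lie. This extends results of Trofimov and Losert from polynomial growth to stretched exponential growth. For compact neighbourhoods, viewed as approximate subgroups, we obtain a gap between polynomial and stretched exponential commensurability.
\end{abstract}

\maketitle

\section{Introduction}

Schlichting's Theorem replaces a subgroup that is almost normal by one that is normal. It is due to Schlichting \cite{Sch} and, independently, to Bergman and Lenstra \cite{BL}. Its basic form is the following.

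\begin{fact}\label{fact-sch}
Let $H$ be a subgroup of $G$. The indices $[H:H\cap gHg^{-1}]$, $g\in G$, have a finite upper bound if and only if $H$ is commensurable with a normal subgroup of $G$.
\end{fact}

Wagner \cite{Wag} extended this to many other structures, and Zou \cite{Zou} to approximate subgroups. Explicit bounds for subspaces and modular lattices are given in \cite{KP,PR}. All these results assume a bound on the whole family of conjugates. We ask what happens without that assumption: if there is no invariant object, how fast must the indices grow? It is convenient to measure this in a graph.

\begin{definition}
Let $G$ act vertex-transitively on a connected graph $X$ of finite degree $d$, and let $H$ be the stabilizer of a vertex $o$. Write $B(x,n)$ for the ball of radius $n$ around $x$. The \textsl{subdegree growth} of the action is
$$\sigma(n):=\max\{|Hy|:y\in B(o,n)\}.$$
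\end{definition}

The $H$-orbit of the vertex $go$ has size $[H:H\cap gHg^{-1}]$, so the hypothesis of Fact \ref{fact-sch} says that $\sigma$ is bounded. We show that it suffices to check a much weaker bound on one ball.

\begin{theorem*}
For every $d$ there is a constant $C$ with the following property. Let $G,X,H$ be as above, with $X$ of degree $d$. If $\sigma(CL^{26})\leq e^{L}$ for some real $L\geq 1$, then $G$ has a normal subgroup $N$ with
$$[H:H\cap N]\leq e^{CL^3}\quad\text{and}\quad [N:H\cap N]\leq e^{CL^3}.$$
In particular, either $\sigma$ is bounded, or $\sigma(n)>\exp((n/C)^{1/26})$ for all $n\geq C$.
\end{theorem*}

Recall that $H\leq G$ is \textsl{commensurated} if it is commensurable with each of its conjugates.

\begin{corollary}\label{cor-fg}
Let $H$ be a commensurated subgroup of a finitely generated group $G$ with word length $|\cdot|$. Either $H$ is commensurable with a normal subgroup of $G$, or there is $c>0$ such that for all large $n$
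$$\max_{|g|\leq n}\,[H:H\cap gHg^{-1}]\geq\exp(cn^{1/26}).$$
\end{corollary}

The Main Theorem also bears on volume growth. Trofimov \cite{Tro} proved that a vertex-transitive graph of polynomial growth is, up to finite blocks, acted on with finite stabilizers by a virtually nilpotent group. Losert \cite{Los} proved that a compactly generated locally compact group of polynomial growth has a compact normal subgroup with Lie quotient. Using the structure of finite approximate subgroups \cite{BGT}, Tessera and Tointon \cite{TT} obtained a finitary form of Trofimov's theorem, which reaches past polynomial growth by an ineffective amount. Trofimov conjectured that the reduction to finite stabilizers holds for every subexponential growth rate, and Cornulier \cite{Cor} disproved this. We show that it holds throughout a stretched exponential range.

\begin{corollary}\label{cor-graph}
Let $X$ be a connected, locally finite, vertex-transitive graph with $\liminf_n n^{-1/26}\log|B(o,n)|=0$. Then $\Aut(X)$ has a normal subgroup $N$ with finite orbits such that $\Aut(X)/N$ acts on $X/N$ with finite stabilizers. In particular, $X$ is quasi-isometric to a Cayley graph.
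\end{corollary}

Grigorchuk's Gap Conjecture with parameter $\beta>0$ predicts that a finitely generated group of growth below $\exp(n^\beta)$ has polynomial growth \cite{Gri}. As far as we know it is open for every $\beta$. Corollary \ref{cor-graph} shows that, for $\beta<1/26$, its analogue for vertex-transitive graphs has no counterexamples other than graphs quasi-isometric to counterexamples among groups. We know of no earlier stretched exponential bound in either corollary.

For approximate subgroups the gap is in a different place. As in \cite{Zou}, two subsets of a group are \textsl{$k$-commensurable} if each is covered by $k$ left translates of the other. The model examples of approximate subgroups are the compact symmetric identity neighbourhoods $W$ in a locally compact group. Let $\kappa(n)$ be the least $k$ such that $W$ is $k$-commensurable with $gWg^{-1}$ for all $g\in W^n$. The theorem of \cite{Zou} applies when $\kappa$ is bounded. In the real Heisenberg group, $\kappa$ is unbounded but only grows polynomially. Polynomial growth turns out to be the only new possibility.

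\begin{corollary}\label{cor-lc}
Let $G$ be a locally compact group generated by a compact symmetric identity neighbourhood $W$. Then one of the following holds.
\begin{enumerate}
\item There is $c>0$ such that $\kappa(n)\geq\exp(cn^{1/26})$ for all large $n$.
\item $\kappa$ is polynomially bounded, and $G$ has a compact normal subgroup with Lie quotient.
\end{enumerate}
The second case holds if the Haar measure of $W^n$ is $\exp(o(n^{1/26}))$.
\end{corollary}

The exponent $1/26$ has not been optimized. The example below shows that it cannot exceed $0.77$. We do not know whether $1/2$ is admissible. Our proof treats the family of all conjugates of $H$, and we make no claim about orbits under an arbitrary group of automorphisms.

\section{Examples and Preliminaries}\label{sec2}

We begin with a variant of Cornulier's construction \cite{Cor}, which shows that a stretched exponential is the right kind of bound. It is not used later.

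\begin{example}
Let $\Gamma$ be the first Grigorchuk group, acting on the binary tree. At all sufficiently deep levels, the same number $\ell(\gamma)$ of sections of $\gamma\in\Gamma$ are directed generators. The function $\ell$ is unbounded because $\Gamma$ is a branch group. It is at most the size of the inverted orbit of the ray $1^\infty$ under any word representing $\gamma$, so $\ell(\gamma)=O(|\gamma|^{0.77})$ by \cite{BE}. Let $\Omega$ be the $\Gamma$-set of germs of elements of $\Gamma$ at $1^\infty$, and let $A\subseteq\Omega$ consist of the finitary germs. Then $|\gamma A\setminus A|=\ell(\gamma)$. Put
$$G:=(\mathbb Z/2)^{(\Omega)}\rtimes\Gamma,\qquad H:=(\mathbb Z/2)^{(A)}.$$
The group $G$ is finitely generated, and $[H:H\cap g^{-1}Hg]=2^{\ell(\gamma)}$ when $g$ has image $\gamma$ in $\Gamma$. So the indices are unbounded, but at most $\exp(O(|g|^{0.77}))$.
\end{example}

Here is the idea of the proof of the Main Theorem. Inside the stabilizer of $o$ we choose the subgroup $K$ that best balances large measure against small orbits on distant vertices. We then multiply the conjugates of $K$ met by a random walk on $X$. An entropy inequality shows that the balance hardly deteriorates along the way. On the other hand, no distribution on $G$ is much better balanced than $K$. For a suitable weighting, this forces the product to have almost the same orbits as its last factor. Bounded degree turns ``almost'' into ``exactly'', so the conjugates met by the walk generate a compact group. Finally, we intersect compact groups of this kind to obtain one that does not depend on the base vertex.

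Several ingredients are borrowed. The choice of $K$ is in the spirit of the measuring argument of Chermak and Delgado \cite{CD}. Lemma \ref{lem-max}(1) is an entropy analogue of Ball's convolution inequality for Brascamp--Lieb data (see \cite{BCCT}), and is related to the fibring inequality of \cite{GGMT}. Lemma \ref{lem-compact} ends with the random subproduct trick \cite{BCFLS}. The counting of predictors in Lemma \ref{lem-gradient} comes from online learning \cite{BPS}.

\medskip
In this section and the next, we replace $G$ by the closure of its image in $\Aut(X)$, for the topology of pointwise convergence. Then $G$ is locally compact, the vertex stabilizers $G_x$ are compact and open, and $U:=G_o$ has the same orbits as $H$. It suffices to find an \textsl{open} normal subgroup of this closure satisfying the two bounds with $U$ in place of $H$: by density, its preimage in the original group has the same two indices. Let $\mu$ be the left Haar measure with $\mu(U)=1$. We may assume $d\geq1$.

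\begin{lemma}\label{lem-unimod}
If $G$ is not unimodular, then $\sigma(n)\geq(1+1/d)^n$ for all $n\in\mathbb N$.
\end{lemma}
\begin{proof}
The function $x\mapsto\mu(G_x)$ is not constant, so there are adjacent $x,y$ with $q:=\mu(G_x)/\mu(G_y)>1$. As $q=|G_xy|/|G_yx|$ is a ratio of integers at most $d$, we have $q\geq1+1/d$. Choose $g$ with $gx=y$, and put $z=g^nx$. Then $z\in B(x,n)$ and $|G_xz|\geq\mu(G_x)/\mu(G_z)=q^n$.
\end{proof}

We use the following theorem of Babai, Cameron and P\'alfy \cite{BCP}.

\begin{fact}\label{fact-bcp}
For every $d$ there is $c_0\geq1$ such that a primitive permutation group of finite degree $k$, all of whose composition factors have order at most $d!$, has order at most $k^{c_0}$.
\end{fact}

\begin{lemma}\label{lem-subnormal}
Let $J\leq K$ be open subgroups of $U$. Then $J$ contains an open subnormal subgroup $J'$ of $K$ with $[K:J']\leq[K:J]^{c_0}$.
\end{lemma}
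\begin{proof}
Let $U_i$ be the pointwise stabilizer of $B(o,i)$. Each $U_i/U_{i+1}$ embeds in a power of $\Sym(d)$. Hence all subgroups of the finite groups $U/U_i$ have composition factors of order at most $d!$.

We argue by induction on $[K:J]$, the case $J=K$ being trivial. Choose a maximal subgroup $J_1$ of $K$ containing $J$, and let $K_1$ be its normal core in $K$. Fact \ref{fact-bcp} gives $[K:K_1]\leq[K:J_1]^{c_0}$. Since $[K_1:K_1\cap J]\leq[J_1:J]$, we conclude by applying the induction hypothesis to $K_1\cap J\leq K_1$.
\end{proof}

From now on $G$ is assumed to be unimodular. A \textsl{random element} $Z$ of $G$ always has a locally constant, compactly supported density $f$. Its entropy is $h(Z):=-\int f\log f\,d\mu$. For a vertex $y$, the variable $Zy$ takes finitely many values, and we write $\Ent(Zy)$ for its Shannon entropy. We use the standard properties of entropy, in particular the chain rule $h(Z)=\Ent(Zy)+h(Z\mid Zy)$ and the inequality $h(ZZ')\geq h(Z)$ for independent $Z,Z'$.

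\begin{definition}
For a finitely supported nonnegative measure $\omega$ on the vertices, put
$$b_\omega(Z):=\sum_y\omega(y)\Ent(Zy),\qquad \Phi_\omega(Z):=h(Z)-b_\omega(Z).$$
We identify a compact open subgroup $K$ with its uniform random element. Thus $h(K)=\log\mu(K)$ and $b_\omega(K)=\sum_y\omega(y)\log|Ky|$.
\end{definition}

Both $b_\omega$ and $\Phi_\omega$ are unchanged when $Z$ is translated on the left.

\begin{lemma}\label{lem-crude}
If the law of $Z$ is right-invariant under a compact open subgroup $K$, then
$$\log|Ky|\leq\Ent(Zy)\leq h(Z)-\log\mu(K)+\log|Ky|.$$
\end{lemma}
\begin{proof}
The law of $Zy$ is a mixture of uniform distributions on translates of $Ky$, which gives the first inequality. The conditional laws of $Z$ given $Zy$ are right-invariant under $K\cap G_y$. Hence $h(Z\mid Zy)\geq\log\mu(K\cap G_y)$, which gives the second.
\end{proof}

\begin{lemma}\label{lem-max}
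Let $\omega$ be $U$-invariant and write $\Phi=\Phi_\omega$.
\begin{enumerate}
\item If $Z,Z'$ are independent and $Z'$ takes values in $U$, then
$$\Phi(ZZ')+\Phi(Z'\mid ZZ')\geq\Phi(Z)+\Phi(Z'),$$
where $\Phi(Z'\mid ZZ')$ is the average of $\Phi$ over the conditional laws.
\item Some open normal subgroup $K$ of $U$ maximizes $\Phi$ among all random elements of $U$.
\item If $k$ is uniform in this $K$ and independent of $Z$, then $\Phi(Zk)\geq\Phi(Z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The chain rule gives $h(ZZ')+h(Z'\mid ZZ')=h(Z)+h(Z')$. For every vertex $y$,
\begin{align*}
\Ent(Z'y)+\Ent(ZZ'y\mid Z'y)&=\Ent(ZZ'y)+\Ent(Z'y\mid ZZ'y)\\
&\geq\Ent(ZZ'y)+\Ent(Z'y\mid ZZ').
\end{align*}
By independence, $\Ent(ZZ'y\mid Z'y)=\sum_z\Prob(Z'y=z)\Ent(Zz)$. As $\omega$ is $U$-invariant, the sum of this term against $\omega$ is $b_\omega(Z)$. Summing the displayed inequality against $\omega$ proves (1).

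(2) Let $U'$ be the pointwise stabilizer in $U$ of the support of $\omega$. It is open and normal in $U$. Averaging a law on the right over $U'$ does not decrease $h$ and does not change $b_\omega$. So we are maximizing a continuous function of a probability measure on the finite group $U/U'$, and a maximizer exists.

By (1), a product of independent maximizers is a maximizer. After a left translation, a maximizer gives positive mass to the identity of $U/U'$. Its convolution powers then converge to the uniform measure on the subgroup generated by its support, so this subgroup is a maximizer. In the same way, two maximizing subgroups generate a maximizing subgroup. Hence there is a largest one. It is normal, since $\Phi$ is invariant under conjugation by $U$.

(3) Apply (1) with $Z'=k$, noting that $\Phi(k\mid Zk)\leq\Phi(k)$ by (2).
\end{proof}

\section{Proof of the Main Theorem}

Fix $L\geq1$, and let $c_0$ be as in Fact \ref{fact-bcp}. Put
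$$w:=\lceil200c_0L\rceil,\qquad D:=\lceil(2w^2+3)L/\log2\rceil.$$
Let $m$ be the least positive integer with $m\geq32(d+1)^2(D+2)^5\log(m+1)$, and put
$$T:=8(D+2)^2m,\qquad r:=180wT,\qquad R:=180w^3r.$$
With constants depending only on $d$, we have $D=O(L^3)$ and $R=O(L^{25}\log(2L))$. So for a suitable $C$, the hypothesis of the Main Theorem implies
\begin{equation}\label{eq-hyp}
\sigma(2R)\leq e^L.
\end{equation}
As $R\geq dL$, Lemma \ref{lem-unimod} shows that $G$ is indeed unimodular.

By the \textsl{random walk} on $X$ we mean the chain $P$ that moves from $x$ to a uniformly chosen vertex of $B(x,1)$. For $j\geq1$, define the probability measure
$$\nu^j_x:=\frac1j\sum_{i=0}^{j-1}P^i(x,\cdot).$$
These measures depend $G$-equivariantly on $x$. In particular, $\nu_x^j$ is $G_x$-invariant.

For $s\geq0$, let $M(s)$ be the maximum of $h(Z)-s\,b_{\nu^R_o}(Z)$ over random elements $Z$ of $U$. By \eqref{eq-hyp}, $0\leq M(s)-M(s+w)\leq wL$. Hence the second differences $M(jw-w)-2M(jw)+M(jw+w)$ for $w\leq j<2w$ have sum at most $wL$. So we can fix $\lambda\in[w^2,2w^2]$ with
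\begin{equation}\label{eq-window}
M(\lambda-w)-2M(\lambda)+M(\lambda+w)\leq L.
\end{equation}
Put $\omega_x:=2\nu^r_x+\lambda\nu^R_x$, and let $K$ be the subgroup given by Lemma \ref{lem-max} for $\omega_o$. Since $K$ is normal in $U$, we may define $K_{go}:=gKg^{-1}$. Write
$$a:=\log\mu(K),\qquad\beta:=b_{\nu^R_o}(K).$$
On random elements of $U$ we have $0\leq b_{\nu^r_o}\leq L$. Therefore
\begin{equation}\label{eq-K}
a-\lambda\beta\geq\Phi_{\omega_o}(K)\geq M(\lambda)-2L.
\end{equation}
Comparing $K$ with $U$ itself, we also get
\begin{equation}\label{eq-depth}
\mu(K)\geq e^{-(\lambda+2)L},\qquad\text{whence}\qquad e^L\leq2^D\mu(K).
\end{equation}

We first show that passing to a subgroup of $K$ of moderate index leaves most orbits exactly as they are.

\begin{lemma}\label{lem-dense}
For every open subgroup $J$ of $K$,
$$\nu^R_o\{y:Jy\neq Ky\}\leq\frac{c_0\log[K:J]}{\lambda\log2}.$$
\end{lemma}
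\begin{proof}
Take $J'\leq J$ as in Lemma \ref{lem-subnormal}. From $\Phi_{\omega_o}(J')\leq\Phi_{\omega_o}(K)$ and $J'y\subseteq Ky$ we obtain
$$\lambda\sum_y\nu^R_o(y)\log\frac{|Ky|}{|J'y|}\leq\log[K:J']\leq c_0\log[K:J].$$
As $J'$ is subnormal in $K$, the ratio $|Ky|/|J'y|$ is an integer. So it is at least $2$ whenever $Jy\neq Ky$.
\end{proof}

Let $x_0=o,x_1,\ldots,x_T$ be the random walk. Given this path, let $k_t$ be independent uniform elements of $K_{x_t}$, and put $Z_t:=k_0k_1\cdots k_t$. Entropies of $Z_t$ are always computed for a fixed path, and then averaged over paths. Define
$$\gamma:=\E\,h(Z_T)-a,\qquad\varepsilon:=\E\,b_{\nu^R_{x_T}}(Z_T)-\beta,\qquad\rho:=\E\,b_{\nu^r_{x_T}}(Z_T).$$
All three are nonnegative; for $\varepsilon$ this follows from Lemma \ref{lem-crude}. The next lemma is the key step.

\begin{lemma}\label{lem-key}
We have $\gamma\leq15wL$ and $\varepsilon\leq6L/w$.
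\end{lemma}
\begin{proof}
By Lemma \ref{lem-crude} and \eqref{eq-hyp},
\begin{equation}\label{eq-crude}
\Ent(Z_ty)\leq h(Z_t)-a+L\qquad\text{for all }y\in B(x_t,2R).
\end{equation}
As $h(Z_t)$ is non-decreasing in $t$, the right side has mean at most $\gamma+L$. Put
$$e_1:=T\Big(\frac2r+\frac\lambda R\Big)(\gamma+L),\qquad e_2:=\frac{\lambda r}R(\gamma+L).$$
Each of $2T/r$, $\lambda T/R$ and $\lambda r/R$ is at most $1/(90w)$. Thus
\begin{equation}\label{eq-error}
e_1+e_2\leq\frac{\gamma+L}{30w}.
\end{equation}

We start with a lower bound. Lemma \ref{lem-max}(3), applied at the vertex $x_{t+1}$, gives $\Phi_{\omega_{x_{t+1}}}(Z_{t+1})\geq\Phi_{\omega_{x_{t+1}}}(Z_t)$. Given $x_0,\ldots,x_t$, the mean of the measure $\omega_{x_{t+1}}$ is at most
$$\omega_{x_t}+\frac2rP^r(x_t,\cdot)+\frac\lambda RP^R(x_t,\cdot).$$
So by \eqref{eq-crude}, the mean of $\Phi_{\omega_{x_t}}(Z_t)$ drops by at most $e_1/T$ at each step. Together with \eqref{eq-K}, this yields
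\begin{equation}\label{eq-lower}
a+\gamma-2\rho-\lambda(\beta+\varepsilon)\geq M(\lambda)-2L-e_1.
\end{equation}

Next comes an upper bound. Let $0\leq s\leq\lambda$ and let $z$ be a vertex. Conditioned on $Z_Tz$, the variable $Z_T$ is a left translate of a random element of $G_z$. The definition of $M(s)$, transported to $z$, applies to each conditional law. Conditioning does not increase $b_{\nu^R_z}$ on average, so
$$h(Z_T)\leq\Ent(Z_Tz)+M(s)+s\,b_{\nu^R_z}(Z_T).$$
Average this over $z$ with law $\nu^r_{x_T}$. The mean of $\nu^R_z$ is at most
$$\nu^R_{x_T}+\frac1R\sum_{i=R}^{R+r-1}P^i(x_T,\cdot).$$
Using \eqref{eq-crude} and averaging over paths, we get
\begin{equation}\label{eq-upper}
a+\gamma-\rho-s(\beta+\varepsilon)\leq M(s)+e_2.
\end{equation}

Subtracting \eqref{eq-lower} from \eqref{eq-upper} with $s=\lambda-w$ gives
$$\rho+w(\beta+\varepsilon)\leq M(\lambda-w)-M(\lambda)+2L+e_1+e_2.$$
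Since $a-(\lambda+w)\beta\leq M(\lambda+w)$, inequality \eqref{eq-K} gives $w\beta\geq M(\lambda)-2L-M(\lambda+w)$. Hence, by \eqref{eq-window},
\begin{equation}\label{eq-cost}
\rho+w\varepsilon\leq5L+e_1+e_2.
\end{equation}
Finally, \eqref{eq-upper} with $s=\lambda$, together with \eqref{eq-K}, gives $\gamma\leq\rho+\lambda\varepsilon+2L+e_2$. As $\lambda\leq2w^2$, it follows from \eqref{eq-cost} and \eqref{eq-error} that
$$\gamma+L\leq10wL+3L+(2w+1)(e_1+e_2)\leq13wL+\tfrac1{10}(\gamma+L).$$
So $\gamma+L\leq15wL$. Then $e_1+e_2\leq L/2$, and \eqref{eq-cost} gives $\varepsilon\leq6L/w$.
\end{proof}

Let $\mathcal N$ be the family of compact open subgroups $N$ of $G$ with $\mu(N)\leq2^D\mu(K)$. It is closed under conjugation and under taking open subgroups.

\begin{lemma}\label{lem-compact}
With probability at least $1/2$, the group $\langle K_{x_0},\ldots,K_{x_T}\rangle$ belongs to $\mathcal N$.
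\end{lemma}
\begin{proof}
Fix a path and write $K^*:=K_{x_T}$. Let $v,v'$ be independent copies of $Z_T$, and let $y$ be an independent vertex with law $\nu^R_{x_T}$. Put
$$u:=v^{-1}v',\qquad O:=K^*y,\qquad J:=K^*\cap u^{-1}K^*u.$$
If $uy\in O$ and $Jy=O$, then $uO=(uJu^{-1})uy\subseteq K^*uy=O$, so $uO=O$. We bound the probability that one of these two conditions fails.

For fixed $y$, let $p$ be the law of $Z_Ty$. It is the average over $v$ of the uniform distribution on $vO$. So $\Ent(Z_Ty)-\log|O|$ is the mean relative entropy of this uniform distribution with respect to $p$. That relative entropy is at least $-\log p(vO)\geq1-p(vO)$. Hence
$$\Ent(Z_Ty)-\log|O|\geq\Prob(v'y\notin vO)=\Prob(uy\notin O).$$
Averaging over $y$ and the path, the first condition fails with probability at most $\varepsilon$.

For the second condition, note that all conjugates of $K$ have the same measure. Therefore
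\begin{align*}
[K^*:J]&=[v'K^*v'^{-1}:v'K^*v'^{-1}\cap vK^*v^{-1}]\\
&\leq[K:K\cap v'K^*v'^{-1}]\,[K:K\cap vK^*v^{-1}]
=\frac{\mu(Kv'K^*)}{\mu(K)}\cdot\frac{\mu(KvK^*)}{\mu(K)}.
\end{align*}
The density of $Z_T$ is constant on each double coset $KgK^*$, so the mean of $\log\mu(KvK^*)$ is at most $h(Z_T)$. Averaging over paths as well, $\log[K^*:J]$ has mean at most $2\gamma$. Given the path, $y$ is independent of $J$, so we can apply Lemma \ref{lem-dense} at $x_T$. With Lemma \ref{lem-key}, we obtain
$$\Prob(uO\neq O)\leq\varepsilon+\frac{2c_0\gamma}{\lambda\log2}\leq\frac{50c_0L}w\leq\frac14.$$

So with probability at least $1/2$, the path admits a vertex $y$ for which the conditional probability of $uO=O$ exceeds $1/2$. Fix such a path and vertex, and let $Q$ be the setwise stabilizer of $O$. Then $\mu(Q)\leq|O|\leq e^L$, so $Q\in\mathcal N$ by \eqref{eq-depth}.

Now $u$ is a product of independent uniform elements of the groups $K_{x_t}$, and each of these groups occurs. Suppose one of them is not contained in $Q$, and consider the last factor of $u$ drawn from such a group. Given the other factors, $u\in Q$ holds only if this factor lies in one specified left coset of $Q$. That has probability at most $1/2$, a contradiction. Thus $Q$ contains every $K_{x_t}$.
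\end{proof}

It remains to pass from these random compact groups to a normal one. For $N\in\mathcal N$, define
$$\varphi_N(x):=\nu^m_x\{y:K_y\leq N\},$$
and put $\eta:=1/(4(D+2))$ and $\alpha:=\eta/(D+2)$.

\begin{lemma}\label{lem-exist}
For every vertex $x$ there is $N\in\mathcal N$ with $\varphi_N(x)\geq1-\eta$.
\end{lemma}
\begin{proof}
Suppose not. By transitivity, $\varphi_N(x)<1-\eta$ for all $N\in\mathcal N$ and all $x$. Let $0=\tau_0\leq\tau_1\leq\cdots\leq\tau_{T/m}$ have independent increments, uniform in $\{0,\ldots,m-1\}$ and independent of the walk. Put $V_j:=\langle K_{x_{\tau_i}}:i\leq j\rangle$. By Lemma \ref{lem-compact}, $V_j\in\mathcal N$ with probability at least $1/2$.

Given $x_{\tau_0},\ldots,x_{\tau_j}$, the vertex $x_{\tau_{j+1}}$ has law $\nu^m_{x_{\tau_j}}$. So if $V_j\in\mathcal N$, then $V_{j+1}\neq V_j$ with conditional probability at least $\eta$. The expected number of $j<T/m$ with $V_j\in\mathcal N$ and $V_{j+1}\neq V_j$ is therefore at least $\eta T/(2m)=D+2$. But each such step at least doubles the measure, starting from $\mu(K)$, so there are never more than $D+1$ of them.
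\end{proof}

The measures $\nu^m_x$ at adjacent vertices need not be close, since $X$ may be non-amenable. Nevertheless, the members of $\mathcal N$ can hardly tell them apart.

\begin{lemma}\label{lem-gradient}
If $N\in\mathcal N$ and $x,x'$ are adjacent, then $\varphi_N(x)-\varphi_N(x')\leq\alpha$.
\end{lemma}
\begin{proof}
We may assume $x'=o$. Let $s_1,\ldots,s_m$ be independent and uniform in the compact open set $\{g:go\in B(o,1)\}$, and put $g_t:=s_1\cdots s_t$. Then $(g_to)_t$ is the random walk. Let $y:=g_mo$. For $0\leq t<m$ define
$$N_t:=g_tNg_t^{-1},\qquad f_t:=\mathbf 1[K_y\leq N_t],\qquad\xi_t:=\mathbf 1[s_{t+1}o=x]-\mathbf 1[s_{t+1}o=o].$$
The $\xi_t$ are independent, have mean zero, and lie in $[-1,1]$. Note that $f_t=1$ exactly when $K_z\leq N$ for $z=s_{t+1}\cdots s_mo$. Given $s_{t+1}$, this $z$ has law $P^{m-t-1}(s_{t+1}o,\cdot)$. Hence
\begin{equation}\label{eq-corr}
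\E\sum_{t<m}\xi_tf_t=\frac m{d+1}\big(\varphi_N(x)-\varphi_N(o)\big).
\end{equation}

For $I\subseteq\{0,\ldots,m-1\}$, let $f^I_t$ be $1$ if $I\cap[0,t]\neq\emptyset$ and $\bigcap_{i\in I,\,i\leq t}N_i\leq N_t$, and $0$ otherwise. For fixed $I$, the variable $f_t^I$ depends only on $s_1,\ldots,s_t$. So $\sum_t\xi_tf^I_t$ is a sum of martingale differences bounded by $1$.

We claim that for every outcome there is $I$ with $|I|\leq D+1$ and $f_t=f_t^I$ for all $t$. Go through the times $t$ with $f_t=1$ in increasing order. Put the first one in $I$. Put a later one in $I$ if $N_t$ does not contain the intersection of the $N_i$ chosen so far. All these intersections contain $K_y$, and it follows that $f_t=f^I_t$ for all $t$. Each new choice at least halves the measure of the intersection, which stays between $\mu(K)$ and $2^D\mu(K)$. This proves the claim.

There are at most $(m+1)^{D+1}$ sets $I$ of this size. By the exponential moment bound of Azuma and Hoeffding,
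$$\E\sum_{t<m}\xi_tf_t\leq\E\max_{|I|\leq D+1}\sum_{t<m}\xi_tf_t^I\leq\sqrt{2m(D+1)\log(m+1)}.$$
By \eqref{eq-corr} and the choice of $m$, we get $\varphi_N(x)-\varphi_N(o)\leq1/(4(D+2)^2)=\alpha$.
\end{proof}

For $\eta\leq s\leq2\eta$ and a vertex $x$, define
$$N_x(s):=\bigcap\{N\in\mathcal N:\varphi_N(x)\geq1-s\}.$$
The family being intersected is non-empty by Lemma \ref{lem-exist}. Any $D+2$ of its members contain a common $K_y$, because $(D+2)s\leq1/2$. So their intersection has measure at least $\mu(K)$. It is therefore impossible to choose $D+2$ members so that each one after the first strictly shrinks the intersection of its predecessors. Hence $N_x(s)$ is the intersection of at most $D+1$ members. In particular, it belongs to $\mathcal N$ and contains some $K_y$.

The group $N_o(s)$ decreases with $s$, and its measure stays between $\mu(K)$ and $2^D\mu(K)$. So it takes at most $D+1$ values. Among the $D+2$ numbers $\eta+j\alpha$ with $0\leq j\leq D+1$, we thus find consecutive ones $s$ and $s+\alpha$ with $N_o(s)=N_o(s+\alpha)$. Since $N_{go}(s)=gN_o(s)g^{-1}$, and likewise for $s+\alpha$, the same equality holds at every vertex. For adjacent $x,x'$, Lemma \ref{lem-gradient} now gives
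$$N_{x'}(s)=N_{x'}(s+\alpha)\leq N_x(s).$$
By symmetry and connectedness of $X$, the group $N:=N_x(s)$ does not depend on $x$. So it is normal in $G$. It contains a conjugate of $K$, hence $K$ itself. Finally, by \eqref{eq-depth},
$$[U:U\cap N]\leq[U:K]\leq e^{(2w^2+2)L},\qquad[N:U\cap N]\leq[N:K]\leq2^D,$$
and both bounds are $\exp(O(L^3))$.

For every vertex $y$ we now have $|Uy|\leq[UN:N]\,|Ny|=[U:U\cap N]\,[N:U\cap N]$, so $\sigma$ is bounded. Taking $L=(n/C)^{1/26}$ gives the last assertion of the Main Theorem, and the proof is complete. \qed

\section{Growth and Approximate Subgroups}

We now deduce the three corollaries. The first and the third use the following standard construction. Let $G$ be generated by a symmetric set $S\ni1$, and let $H$ be a subgroup such that $HSH=FH$ for a finite set $F$. Join distinct cosets $gH$ and $g'H$ if $g^{-1}g'\in HSH$. This \textsl{coset graph} is connected and locally finite, and $G$ acts on it vertex-transitively. If $F\subseteq S^k$, then the ball of radius $n$ around $H$ is contained in $S^{kn}H/H$. Therefore
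\begin{equation}\label{eq-coset}
\sigma(n)\leq\max_{g\in S^{kn}}[H:H\cap gHg^{-1}].
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor-fg}]
Take $S$ finite. As $H$ is commensurated, $HSH$ is a finite union of left cosets of $H$. Apply the Main Theorem to the coset graph and use \eqref{eq-coset}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-graph}]
Since $\sigma(n)\leq|B(o,n)|$, the Main Theorem gives a normal subgroup $N$ of $\Aut(X)$ commensurable with the stabilizer $H$ of $o$. The orbits of $N$ are finite and have equal diameters, so $X\to X/N$ is a quasi-isometry. The stabilizer of the vertex $No$ in $\Aut(X)/N$ is the finite group $HN/N$. By the \v Svarc--Milnor lemma, $\Aut(X)/N$ is finitely generated and quasi-isometric to $X/N$.
\end{proof}

For the last corollary we need three classical results.

\begin{fact}\label{fact-lie}
\begin{enumerate}
\item A locally compact group that is compact modulo its identity component has a largest compact normal subgroup, and the quotient is a Lie group \textup{(}Gleason--Yamabe; see \cite{MZ}\textup{)}.
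\item A subgroup of $\mathrm{GL}_k(\mathbb R)$ all of whose elements have only eigenvalues of modulus $1$ is conjugate to a group of block triangular matrices with orthogonal diagonal blocks \cite{CG}.
\item A connected Lie group in which every $\Ad(g)$ has only eigenvalues of modulus $1$ has polynomial volume growth \cite{Gui}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Corollary \ref{cor-lc}]
Suppose that (1) fails, so that
\begin{equation}\label{eq-slow}
\liminf_n n^{-1/26}\log\kappa(n)=0.
\end{equation}
For $g\in G$, the number of translates of $W$ needed to cover $gWg^{-1}$ changes only by a bounded factor if we replace $W$ by another compact identity neighbourhood, or factor out a compact normal subgroup.

Let $G^\circ$ be the identity component, and let $H$ be the preimage of a compact open subgroup of $G/G^\circ$. Then $HWH$ is a finite union of left cosets of $H$, and $[H:H\cap gHg^{-1}]=O(\kappa(n))$ for $g\in W^n$. By \eqref{eq-coset} and \eqref{eq-slow}, the Main Theorem applies to the coset graph. It gives a normal subgroup $N$ commensurable with $H$. By construction, $N$ contains the pointwise stabilizer of finitely many vertices, so it is open. As $N/G^\circ$ is compact, Fact \ref{fact-lie}(1) applies to $N$. The largest compact normal subgroup of $N$ is normal in $G$, and the quotient of $G$ by it is a Lie group.

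It remains to bound $\kappa$. Passing to this quotient, we may assume that $G$ is a Lie group and that $G^\circ$ has no nontrivial compact normal subgroup. We claim that every $\Ad(g)$, $g\in G$, has only eigenvalues of modulus $1$.

Otherwise, replacing $g$ by $g^{-1}$ if necessary, the generalized eigenspaces of $\Ad(g)$ for eigenvalues of modulus greater than $1$ define a nonzero nilpotent real subalgebra. It acts by nilpotent operators on the Lie algebra of $G$. Let $E$ be the corresponding connected subgroup. Its closure $\overline E$ is connected and nilpotent, and $\Ad(\overline E)$ is unipotent. A compact subgroup of $\overline E$ thus has trivial image under $\Ad$, so it is central in $G^\circ$ and hence trivial. It follows that $\overline E$ is simply connected, and so its analytic subgroup $E$ is closed.

Conjugation by $g$ multiplies the Haar measure of $E$ by a constant $q>1$. Thus $g^nWg^{-n}\cap E$ has measure at least a constant times $q^n$. On the other hand, each left translate of $W$ meets $E$ inside a translate of the compact set $W^2\cap E$. So $\kappa$ grows exponentially, contradicting \eqref{eq-slow}. This proves the claim.

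By Fact \ref{fact-lie}(2), the norm of $\Ad(g)$ for $g\in W^n$ is at most a polynomial in $n$. Let $W_0$ be the image of a closed unit ball of the Lie algebra under the exponential map. It is a compact identity neighbourhood, and $gW_0g^{-1}\subseteq W_0^{k}$ for every integer $k\geq\|\Ad(g)\|$. By Fact \ref{fact-lie}(3), $W_0^k$ is covered by polynomially many translates of $W_0$. Hence $\kappa$ is polynomially bounded, and (2) holds.

For the last assertion, return to the original group. If $g\in W^n$, then $gWg^{-1}\subseteq W^{2n+1}$. Choose a symmetric identity neighbourhood $W_1$ with $W_1^2\subseteq W$, and a maximal disjoint family of translates $zW_1$ with $z\in W^{2n+1}$. The corresponding sets $zW$ cover $W^{2n+1}$, so $\kappa(n)$ is at most a constant times the Haar measure of $W^{2n+2}$. The growth assumption therefore excludes (1).
\end{proof}

\end{document}
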